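\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{standing}{Standing Hypothesis}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[A Separator Theorem for CAT(0) Spaces]{A Separator Theorem for CAT(0) Spaces of Bounded Geometry}
\author{Claude}
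\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every subgraph with $n$ vertices in the Cayley graph of a $\CAT(0)$ group has a balanced separator with $O(n/\log n)$ vertices.
All the Poincar\'e profiles of the group satisfy the same bound, which is sharp.
The proof uses only convexity of the metric and a covering bound at one scale; it needs no dimension bound, geodesic completeness, or group action.
As an application, we determine which wreath products over infinite groups, and which finitely generated metabelian groups, embed coarsely in a $\CAT(0)$ group.
For example, $(\Z/2)\wr\Z^2$ has finite asymptotic dimension but embeds coarsely in no $\CAT(0)$ space of bounded geometry.
\end{abstract}

\maketitle

\section{Introduction}

The separation profile of a graph, introduced by Benjamini, Schramm, and Tim\'ar \cite{bst}, measures how many vertices must be deleted from a subgraph with $n$ vertices to break it into pieces of at most half the size.
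Hume \cite{hume} proved that a bounded degree graph of finite Assouad--Nagata dimension has separation profile $O(n/\log n)$.
Hume, Mackay, and Tessera \cite{hmt} obtained this bound for the $L^p$-Poincar\'e profiles $\Lambda^p$, a family of invariants whose first member $\Lambda^1$ is equivalent to the separation profile.
All of these invariants are monotone under coarse embeddings.

A \emph{$\CAT(0)$ group} is a group with a proper, cocompact, isometric action on a proper $\CAT(0)$ space.
Whether such groups have finite Assouad--Nagata dimension is a well-known open problem (see \cite[Section 5]{bcgo} and \cite{ps}).
A positive solution would require a positive answer to the following.

\begin{question}
Are the separation and Poincar\'e profiles of every $\CAT(0)$ group $O(n/\log n)$?
\end{question}

The answer is yes where the dimension is known to be finite, as for symmetric spaces and Euclidean buildings \cite{ls}.
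For $p\le 2$ there is a second route, through comparisons of linear and nonlinear spectral gaps.
These were proved for Hadamard manifolds by Wang \cite{wang} and, using the invariant of Izeki and Nayatani \cite{in}, for geodesically complete spaces with a geometric action by Toyoda \cite{toyoda}.
Together with a volume bound they give the estimate in those cases.
Toyoda's theorem is the closest earlier work we know of.

The first route needs efficient covers at all large scales.
The second needs uniform control of tangent cones, which cocompactness alone does not provide.
We answer the question in general, using one cover at one scale.
Say that $X$ has \emph{bounded geometry} if, for some $s>0$, all balls of radius $s$ can be covered by a bounded number of sets of diameter at most $s/8$.
We write $\cut(Y)$ for the least size of a balanced separator of a finite graph $Y$, and $h_p(Y)$ for its $L^p$-Poincar\'e constant.
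These are defined in Section~\ref{graphs}, along with \emph{regular maps}, a class which includes all coarse embeddings of bounded degree graphs.

\begin{maintheorem}[Theorem~\ref{separator}]\label{A}
Let $\cG$ be a graph with a regular map to a $\CAT(0)$ space of bounded geometry.
There is a constant $C$ such that every subgraph $Y\subseteq\cG$ with $n$ vertices, $2\le n<\infty$, satisfies
\[
\cut(Y)\le \frac{Cn}{\log n}
\qquad\text{and}\qquad
h_p(Y)\le \frac{C}{\log n}\quad\text{for all } p\in[1,\infty).
\]
\end{maintheorem}

\begin{maincorollary}[Corollary~\ref{groups}]\label{B}
The separation profile and the Poincar\'e profiles $\Lambda^p$, $1\le p<\infty$, of every $\CAT(0)$ group are $O(n/\log n)$.
If the group contains $F_2\times F_2$, they are all equivalent to $n/\log n$.
\end{maincorollary}

Both results follow from a statement about measures: a measure that is spread out at scale $R$ has two parts of definite mass whose distance is comparable to $R$.

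\begin{maintheorem}[Theorem~\ref{two sets}]\label{C}
Let $X$ be a $\CAT(0)$ space in which every closed unit ball is covered by $N$ sets of diameter at most $\frac18$.
Let $R\ge1$, and let $\mu$ be a finitely supported probability measure giving mass at most $\frac12$ to each closed ball of radius $R$.
Then there are $A,B\subseteq X$ with $\mu(A)\ge\frac1N$, $\mu(B)\ge\frac15$, and $d(A,B)\ge \frac{R}{16}$.
\end{maintheorem}

Theorems~\ref{A} and~\ref{C} hold, with the same proofs, for Busemann spaces and injective metric spaces.
The proof of Theorem~\ref{C} contracts $X$ into the unit ball about a median of $\mu$.
Centering a measure to produce test functions is an old idea; it is used in \cite{wang,in,toyoda}, and in the geometric separator theorem of Miller, Teng, Thurston, and Vavasis \cite{mttv}.
Here the contraction stops at unit scale, so neither angles nor tangent cones appear.

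Dranishnikov \cite{dranishnikov} showed that a finitely generated group of finite asymptotic dimension embeds coarsely in a finite product of locally finite trees, hence in a proper $\CAT(0)$ space.
Theorem~\ref{A} shows that the target cannot in general be chosen with bounded geometry.
For two classes of groups we obtain complete answers.

\begin{maintheorem}[Theorems~\ref{wreath} and~\ref{metabelian}]\label{D}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item If $G=L\wr H$ with $L$ nontrivial and $H$ infinite, then $G$ embeds coarsely in a $\CAT(0)$ group if and only if $L$ is finite and $H$ is virtually cyclic.
\item If $G$ is metabelian, then $G$ embeds coarsely in a $\CAT(0)$ group if and only if the $\Z[G^{\mathrm{ab}}]$-module $[G,G]$ has Krull dimension at most one.
\end{enumerate}
When the condition fails, $G$ has no regular map to any $\CAT(0)$ space of bounded geometry.
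\end{maintheorem}

The dividing line in (2) is the one found by Jacoboni \cite{jacoboni} for return probabilities of random walks.
Our results do not decide whether $\CAT(0)$ groups have finite Assouad--Nagata dimension.

\section{The Spaces}

\subsection{Convexity}

\begin{definition}
A metric space $X$ is \emph{conical} if one can choose, for all $z,x\in X$, a constant speed geodesic $\sigma_{zx}\colon[0,1]\to X$ from $z$ to $x$ so that
\[
d(\sigma_{zx}(t),\sigma_{zy}(t))\le t\,d(x,y)
\qquad\text{for all } x,y,z\in X \text{ and } t\in[0,1].
\]
\end{definition}

Every $\CAT(0)$ space is conical, by convexity of its metric \cite[Proposition II.2.2]{bh}.
So are Busemann spaces and injective spaces.
We write $B(z,r)$ for the closed ball of radius $r$ about $z$.

\begin{lemma}\label{contraction}
Let $X$ be conical, $z\in X$, and $R\ge1$. The map
\[
F(x)=\sigma_{zx}\Bigl(\frac1{\max\{R,d(z,x)\}}\Bigr)
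\]
is $\frac2R$-Lipschitz, and $d(z,F(x))=\min\{1,d(z,x)/R\}$.
\end{lemma}

\begin{proof}
The formula for $d(z,F(x))$ is immediate.
Put $a=\max\{R,d(z,x)\}$ and $b=\max\{R,d(z,y)\}$, and assume $a\le b$.
Then $b-a\le d(x,y)$.
Passing through the point $\sigma_{zx}(1/b)$ gives
\[
d(F(x),F(y))\le a\Bigl(\frac1a-\frac1b\Bigr)+\frac{d(x,y)}b
\le\frac{2\,d(x,y)}{R}.\qedhere
\]
\end{proof}

\subsection{Bounded geometry}

A proper space with a cocompact group of isometries has bounded geometry.
By volume comparison, so does a Hadamard manifold with Ricci curvature bounded below.
Rescaling the metric, we may take $s=1$ in the definition.

\begin{standing}
Throughout, $X$ is a conical space, and $N$ is an integer such that every closed unit ball of $X$ is covered by $N$ sets of diameter at most $\frac18$.
\end{standing}

\begin{lemma}\label{growth}
For $R\ge1$, every ball $B(z,R)$ is covered by at most $N^{2R}$ closed unit balls.
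\end{lemma}

\begin{proof}
We show by induction that $N^k$ unit balls cover $B(z,1+\frac k2)$.
The case $k=0$ is trivial.
If the claim holds for $k$, that ball is covered by at most $N^{k+1}$ nonempty sets of diameter at most $\frac18$.
Choose a point in each.
Since $X$ is geodesic, every point of $B(z,1+\frac{k+1}2)$ is within $\frac12+\frac18$ of a chosen point.
Now take $k=\lceil 2R-2\rceil$.
\end{proof}

\subsection{Centers}

For a finitely supported probability measure $\mu$ on $X$, put
\[
E(z)=\int d(z,x)\,d\mu(x).
\]
Call $z$ a \emph{center} of $\mu$ if $E(z)<\inf E+\frac1{20}$.
Centers exist without any completeness assumption.
The next lemma says that contracting toward a center does not concentrate the measure.

\begin{lemma}\label{spread}
Let $R\ge1$, and suppose $\mu$ gives mass at most $\frac12$ to every closed ball of radius $R$.
Let $z$ be a center of $\mu$, and let $F$ be the map of Lemma~\ref{contraction}.
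Then
\[
\mu\bigl(F^{-1}B(q,\tfrac14)\bigr)\le\tfrac45\qquad\text{for every } q\in B(z,1).
\]
\end{lemma}

\begin{proof}
Write $U=F^{-1}B(q,\frac14)$ and $\rho=d(z,q)$.
If $\rho<\frac34$, then every $x\in U$ has $d(z,F(x))<1$, hence $d(z,x)<R$.
In this case $\mu(U)\le\frac12$.

Suppose $\rho\ge\frac34$.
The point $F(x)$ lies on a geodesic from $z$ to $x$, so for $x\in U$,
\[
d(q,x)\le \tfrac14+d(z,x)-d(z,F(x))\le d(z,x)-\rho+\tfrac12\le d(z,x)-\tfrac\rho3 .
\]
For all other $x$ we have $d(q,x)\le d(z,x)+\rho$.
Integrating gives
\[
E(q)-E(z)\le\rho\bigl(1-\tfrac43\mu(U)\bigr).
\]
If $\mu(U)>\frac45$, the right side is less than $-\frac{\rho}{15}\le-\frac1{20}$, which contradicts the choice of $z$.
\end{proof}

\begin{theorem}[Theorem~\ref{C}]\label{two sets}
Let $R\ge1$, and let $\mu$ be a finitely supported probability measure on $X$ giving mass at most $\frac12$ to every closed ball of radius $R$.
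Then there are $A,B\subseteq X$ with $\mu(A)\ge\frac1N$, $\mu(B)\ge\frac15$, and $d(A,B)\ge\frac R{16}$.
\end{theorem}

\begin{proof}
Take $z$ and $F$ as in Lemma~\ref{spread}.
The image of $F$ lies in $B(z,1)$, so there is a set $V$ of diameter at most $\frac18$ such that $A=F^{-1}(V)$ has mass at least $\frac1N$.
Choose $q\in F(A)$, and let $B$ be the complement of $F^{-1}B(q,\frac14)$.
By Lemma~\ref{spread}, $\mu(B)\ge\frac15$.
If $x\in A$ and $y\in B$, then $d(F(x),F(y))\ge\frac18$.
Lemma~\ref{contraction} therefore gives $d(x,y)\ge\frac R{16}$.
\end{proof}

\section{The Graphs}\label{graphs}

\subsection{Profiles}

All graphs are simple, and $|Y|$ denotes the number of vertices of $Y$.
For a finite graph $Y$, let $\cut(Y)$ be the least number of vertices whose removal leaves only components with at most $|Y|/2$ vertices.
For $|Y|\ge2$ and $1\le p<\infty$, let
\[
h_p(Y)=\inf_f\frac{\bigl(\sum_{uv\in E(Y)}|f(u)-f(v)|^p\bigr)^{1/p}}{\bigl(\sum_{v}|f(v)-\bar f|^p\bigr)^{1/p}},
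\]
where $f$ ranges over nonconstant real functions on the vertices and $\bar f$ is the mean of $f$.
The \emph{separation profile} and \emph{Poincar\'e profiles} of a graph $\cG$ are
\[
\sep_\cG(n)=\sup \cut(Y),\qquad \Lambda^p_\cG(n)=\sup |Y|\,h_p(Y),
\]
with suprema over subgraphs $Y$ satisfying $2\le|Y|\le n$.
The gradient in \cite{hmt} is defined on vertices, which changes $\Lambda^p$ by a bounded factor when the degree is bounded.
Profiles are compared up to constant factors in the argument and the value.
The profiles of a finitely generated group are those of its Cayley graph.

\subsection{Regular maps}

A map from the vertices of $\cG$ to $X$ is \emph{$\kappa$-regular}, where $\kappa\ge1$, if adjacent vertices have images at distance at most $\kappa$ and every closed unit ball has at most $\kappa$ preimages.
It is \emph{regular} if it is $\kappa$-regular for some $\kappa$.
Every coarse embedding of a bounded degree graph is regular.

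By Lemma~\ref{growth}, a ball of radius $R\ge1$ has at most $\kappa N^{2R}$ preimages under a $\kappa$-regular map.
It follows that regularity does not depend on the scaling of the metric.
It also follows that every vertex of $\cG$ has degree at most $\Delta=\kappa N^{2\kappa}$.

\subsection{Separators}

\begin{theorem}[Theorem~\ref{A}]\label{separator}
There is a constant $C=C(\kappa,N)$ such that every graph $Y$ with $n$ vertices, $2\le n<\infty$, which has a $\kappa$-regular map to $X$ satisfies
\[
\cut(Y)\le \frac{Cn}{\log n}
\qquad\text{and}\qquad
h_p(Y)\le \frac{C}{\log n}\quad\text{for all } p\in[1,\infty).
\]
\end{theorem}

\begin{proof}
We may assume $N\ge5$.
We always have $\cut(Y)\le n$, and the indicator function of a vertex shows that $h_p(Y)\le2\Delta$.
So we may also assume that $n$ is large in terms of $\kappa$ and $N$.

Let $\mu$ be the image in $X$ of the uniform measure on the vertices of $Y$.
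Put $R=\log n/(4\log N)$.
Each ball of radius $R$ has at most $\kappa\sqrt n\le n/2$ preimages, so Theorem~\ref{two sets} applies.
Pulling back the two sets it provides, we find vertex sets $A,B$ with
\begin{equation}\label{far}
|A|,|B|\ge\frac nN,\qquad d_Y(A,B)\ge D:=c\log n,\qquad\text{where } c=\frac1{64\kappa\log N}.
\end{equation}
The distance is allowed to be infinite.

The function $f=\min\{d_Y(A,\cdot),D\}$ changes by at most $1$ along each edge.
It equals $0$ on $A$ and $D$ on $B$, so $|f-\bar f|\ge D/2$ on one of these sets.
Hence
\[
h_p(Y)\le\frac{(\Delta n)^{1/p}}{(D/2)(n/N)^{1/p}}\le\frac{2\Delta N}{c\log n}.
\]

For the separator, consider the disjoint sets $\{v: d_Y(A,v)=j\}$ for integers $1\le j<D$.
One of them has at most $n/(D-1)$ vertices.
After it is removed, each component misses $A$ or $B$, and so has at most $(1-\frac1N)n$ vertices.
If some component still has more than $n/2$ vertices, apply \eqref{far} to that component and repeat.
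There is never more than one such component.
Since $(1-\frac1N)^N<\frac12$, the process ends after at most $N$ steps, and therefore
\[
\cut(Y)\le\frac{Nn}{c\log(n/2)-1}.\qedhere
\]
\end{proof}

\begin{corollary}[Corollary~\ref{B}]\label{groups}
If $\Gamma$ is a $\CAT(0)$ group, then $\sep_\Gamma$ and $\Lambda^p_\Gamma$, $1\le p<\infty$, are $O(n/\log n)$.
If $\Gamma$ contains $F_2\times F_2$, all of them are equivalent to $n/\log n$.
\end{corollary}

\begin{proof}
The space on which $\Gamma$ acts has bounded geometry, and the orbit map is regular.
So Theorem~\ref{separator} gives the upper bounds.

For the lower bounds, a product of two regular trees of degree at least three has separation profile $n/\log n$, and the separation profile is monotone under regular maps \cite{bst}.
Finally, $\sep\simeq\Lambda^1\lesssim\Lambda^p$ for graphs of bounded degree \cite{hmt}.
\end{proof}

\section{Coarse Embeddings}

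\subsection{Lamplighter graphs}

Let $T$ be a finite connected graph, and let $k\ge2$.
The graph $\cL(T,k)$ has vertices $(\omega,v)$, where $v$ is a vertex of $T$ and $\omega$ assigns a value in $\{0,\dots,k-1\}$ to each vertex of $T$.
An edge either moves $v$ along an edge of $T$ or changes $\omega(v)$ by one.

The following estimate is a form of the relation between relaxation times of lamplighter walks and hitting times in the base \cite{pr}.
We include a direct proof.

\begin{lemma}\label{gap}
If $T$ has $m$ vertices and diameter $\rho$, then
\[
h_2(\cL(T,k))^2\ge\frac1{m(\rho+k^2)}.
\]
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_{k-1}$ be an orthonormal eigenbasis for the Laplacian of the path with $k$ vertices, where $e_0$ is constant.
The eigenvalues are $\lambda_j=4\sin^2(\pi j/2k)$, so $\lambda_j\ge4/k^2$ for $j\ge1$.
Expand a function $f$ of mean zero as
\[
f(\omega,v)=\sum_J g_J(v)\prod_{u\in T}e_{J(u)}(\omega(u)),
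\qquad J\in\{0,\dots,k-1\}^T.
\]
Then $\|f\|_2^2=\sum_J\|g_J\|_2^2$.
The sum of the squared differences of $f$ over all edges is $\sum_J\mathcal E_J$, where
\[
\mathcal E_J=\sum_{uv\in E(T)}|g_J(u)-g_J(v)|^2+\sum_{v\in T}\lambda_{J(v)}|g_J(v)|^2 .
\]

If $J\ne0$, choose $u$ with $J(u)\ne0$.
Joining any $v$ to $u$ by a path of length at most $\rho$ and applying the Cauchy--Schwarz inequality gives
$|g_J(v)|^2\le(\rho+k^2/4)\,\mathcal E_J$.
If $J=0$, then $g_0$ has mean zero, so
\[
|g_0(v)|^2\le\max_u|g_0(v)-g_0(u)|^2\le\rho\,\mathcal E_0.
\]
Summing over $v$ and $J$ proves the lemma.
\end{proof}

\begin{corollary}\label{obstruction}
There is a constant $C'=C'(\kappa,N)$ with the following property.
If $T$ has $m$ vertices and diameter $\rho$, and $\cL(T,k)$ has a $\kappa$-regular map to $X$, then
\[
m\,(\log k)^2\le C'(\rho+k^2).
\]
\end{corollary}

\begin{proof}
The graph has $mk^m$ vertices, so Theorem~\ref{separator} gives $h_2\le C/(m\log k)$.
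Compare this with Lemma~\ref{gap}.
\end{proof}

\subsection{Wreath products}

\begin{theorem}[Theorem~\ref{D}(1)]\label{wreath}
Let $L$ and $H$ be finitely generated, with $L$ nontrivial and $H$ infinite.
If $L\wr H$ has a regular map to $X$, then $L$ is finite and $H$ is virtually cyclic.
Conversely, under these two conditions $L\wr H$ embeds coarsely in $F_2\times F_2$.
\end{theorem}

\begin{proof}
Generate $L\wr H$ by generators of $L$ and of $H$.
Its Cayley graph contains $\cL(T,k)$ whenever $T$ is a finite connected subgraph of the Cayley graph of $H$ and the Cayley graph of $L$ contains a path with $k$ vertices.
Thus Corollary~\ref{obstruction} applies to all these graphs with a single constant $C'$.

Take $k=2$, and let $T$ be the ball of radius $r$ in $H$.
The corollary shows that this ball has $O(r)$ elements.
A group of linear growth is virtually cyclic \cite{justin}.

If $L$ were infinite, then for every $k$ we could take $T$ to be a path with $k^2$ vertices.
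The corollary would give $(\log k)^2\le2C'$ for all $k$, which is false.

For the converse, an infinite cyclic subgroup of index $d$ in $H$ gives a subgroup $L^d\wr\Z$ of finite index in $L\wr H$.
This subgroup acts properly on the product of two regular trees of degree $|L|^d+1$.
The action is the standard one, for which a Diestel--Leader graph is a Cayley graph (see \cite{woess}).
That product of trees is quasi-isometric to $F_2\times F_2$.
\end{proof}

\subsection{Metabelian groups}

Call a finite product of Euclidean spaces, locally finite regular trees, symmetric spaces of groups $\SL_n(\R)$, and Bruhat--Tits buildings of groups $\SL_n(\Q_p)$ a \emph{model space}.
Each factor admits a proper cocompact group action (see \cite{borel-harder} for the last two kinds).
Every model space is therefore quasi-isometric to a $\CAT(0)$ group.

A finitely generated subgroup of $\GL_n(\Q)$ acts properly on a model space.
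Indeed, it embeds in $\SL_{n+1}(\Z[1/b])$ for some $b$, and this group is discrete in
$\SL_{n+1}(\R)\times\prod_{p\mid b}\SL_{n+1}(\Q_p)$.

Recall that a finitely generated integral domain with fraction field $K$ has Krull dimension $\operatorname{trdeg}_{\F_p}K$ in characteristic $p$, and $1+\operatorname{trdeg}_\Q K$ in characteristic zero.
The next lemma uses standard constructions; the use of valuations goes back to Bieri and Strebel \cite{bs}.

\begin{lemma}\label{action}
Let $1\to M\to G\to Q\to1$ be an extension of abelian groups $M$ and $Q$, with $G$ finitely generated.
Suppose $M$ is finitely generated over $S=\Z[Q]$ and has exactly one associated prime $P$.
If $\dim S/P\le1$, then $G$ acts properly on a model space.
\end{lemma}

\begin{proof}
Some power of $P$ annihilates $M$, and $M$ embeds in its localization $V=M_P$.
The module $V$ has finite length over $S_P$, with composition factors equal to the fraction field $K$ of $S/P$.

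Suppose first that $q-1\in P$ for all $q\in Q$.
Then $Q$ acts trivially on each $P^iM/P^{i+1}M$, so $G$ is nilpotent.
Hence $G$ embeds in some $\GL_n(\Z)$ \cite{swan}, and we are done.

Otherwise some $q-1$ acts invertibly on $V$.
Since $q$ is central in $Q$, it also acts as zero on $H^2(Q,V)$, so this group vanishes.
Thus $G$ embeds in $V\rtimes Q$.
Replace $M$ by the submodule of $V$ generated by the $V$-coordinates of finitely many generators of $G$.
It now suffices to treat the finitely generated group $M\rtimes Q$.

If $K$ is finite, then $M$ is finite, and the action on $Q\otimes\R$ is proper.
If $K$ is a number field, then $V$ is a finite-dimensional rational vector space.
In that case $M\rtimes Q$ embeds in $\GL_n(\Q)\times Q$ for some $n$, and again we are done.

It remains to treat a global function field $K$.
Let $\Sigma$ be the finite set of normalized discrete valuations of $K$ that do not vanish on the image of $Q$.
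For $v\in\Sigma$, choose $q_v\in Q$ of least positive valuation, and put
\[
S_v=\Z[\{q\in Q: v(q)\ge0\}].
\]
This is a finitely generated ring, and $S=S_v[q_v^{-1}]$.
Let $M_v$ be the $S_v$-submodule of $M$ spanned by a finite set of $S$-module generators.
Then $q_vM_v\subseteq M_v$ and $M=\bigcup_j q_v^{-j}M_v$.
Moreover, the subgroup $qM_v$ depends only on $v(q)$.

The domain $S_v/(P\cap S_v)$ has fraction field $K$, so its quotient by the nonzero element $q_v$ is finite.
A power of $P\cap S_v$ annihilates $M_v$.
It follows that $M_v/q_vM_v$ is finite.

Define a graph $T_v$ with vertices $(j,\,x+q_v^jM_v)$, for $j\in\Z$ and $x\in M$, by joining each such vertex to $(j-1,\,x+q_v^{j-1}M_v)$.
This is a locally finite regular tree.
The group $M\rtimes Q$ acts on it through its affine action on $M$, with $q$ shifting $j$ by $v(q)/v(q_v)$.

We claim that the action on $(Q\otimes\R)\times\prod_{v\in\Sigma}T_v$ is proper.
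Use $(0,M_v)$ as the base vertex of $T_v$.
If $(x,q)$ moves the base point by at most an integer $r$, then $q$ lies in a finite set and $x$ lies in
\[
W=\bigcap_{v\in\Sigma}q_v^{-r}M_v .
\]
So it is enough to show that $W$ is finite.

Intersecting $M$ with a composition series of $V$ gives submodules $0=M^0\subseteq\dots\subseteq M^l=M$ whose successive quotients embed $S$-linearly in $K$.
Let $W_i\subseteq K$ be the image of $W\cap M^i$.
For $v\in\Sigma$, the $S_v$-module $q_v^{-r}M_v\cap M^i$ is finitely generated, so $v$ is bounded below on $W_i$.
For $v\notin\Sigma$, the valuation is nonnegative on the image of $S$.
It is therefore bounded below on $W_i$ by its least value on the images of finitely many generators of $M^i$.
This bound is nonnegative for all but finitely many $v$.
Thus $W_i$ lies in a Riemann--Roch space of $K$, which is finite.
As every $W_i$ is finite, so is $W$.
\end{proof}

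The Krull dimension of a finitely generated $S$-module $M$ is that of the ring $S/\Ann(M)$.
For $M\ne0$, it is the maximum of $\dim S/P$ over the associated primes $P$ of $M$.

\begin{theorem}[Theorem~\ref{D}(2)]\label{metabelian}
For a finitely generated metabelian group $G$, the following are equivalent.
\begin{enumerate}
\item The $\Z[G^{\mathrm{ab}}]$-module $[G,G]$ has Krull dimension at most one.
\item $G$ acts properly on a model space.
\item $G$ embeds coarsely in a $\CAT(0)$ group.
\item $G$ has a regular map to a conical space of bounded geometry.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $M=[G,G]$, $Q=G/M$, and $S=\Z[Q]$.
The module $M$ is generated by the commutators of a finite generating set of $G$.
If $M=0$, all four conditions hold, so assume $M\ne0$.

Suppose (1) holds.
Primary decomposition gives submodules $M_1,\dots,M_l$ with zero intersection, such that each $M/M_i$ has exactly one associated prime.
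Each $G/M_i$ acts properly on a model space by Lemma~\ref{action}, and $G$ embeds in the product of these groups.
This proves (2).
The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) follow by taking orbit maps.

Now suppose (1) fails.
We find lamplighters in $G$ as in \cite{jacoboni}.
Choose $a\in M$ whose annihilator is a prime $P$ with $\dim S/P\ge2$.
The fraction field of $S/P$ is generated by the image of $Q$, so that image contains a transcendence basis.

In characteristic zero, some $t\in G$ has transcendental image.
Then $a$ and $t$ generate a copy of $\Z\wr\Z$, and (4) fails by Theorem~\ref{wreath}.

In characteristic $p$, there are $s,t\in G$ whose images are algebraically independent over $\F_p$.
Include $a$, $s$, and $t$ among the generators of $G$.
Let $T_r$ be the tree with vertices $s^it^j$, $0\le i,j<r$, in which $s^i$ is joined to $s^{i+1}$ and $s^it^j$ is joined to $s^it^{j+1}$.
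It has $r^2$ vertices and diameter at most $3r$.
Map $\cL(T_r,2)$ to $G$ by
\[
(\omega,v)\longmapsto\Bigl(\prod_{u\in T_r}(uau^{-1})^{\omega(u)}\Bigr)v .
\]
The factors in the product commute.
Changing $\omega(v)$ multiplies the image on the right by $a^{\pm1}$, and moving $v$ multiplies it on the right by $s^{\pm1}$ or $t^{\pm1}$.
So edges map to edges.

The map is also injective.
The image in $Q$ determines $v$, and the product then determines $\omega$ because the monomials $s^it^j$ are linearly independent over $\F_p$ in $S/P$.

If (4) held, Corollary~\ref{obstruction} would give $r^2(\log2)^2\le C'(3r+4)$ for every $r$.
This is impossible, so (4) implies (1).
\end{proof}

\end{document}
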